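# Finite generation of fundamental groups with bounded wild ramification, and de Jong's conjecture for all ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a variety over a finite field, with wild ramification bounded by a divisor, is topologically finitely generated. This is a function field form of a question of Shafarevich. For curves, the number of generators is at most linear in the genus and in the degree of the divisor. Along the way we prove de Jong's conjecture for every prime ℓ ≠ p, including the remaining case ℓ = 2, and a Lefschetz theorem for the whole fundamental group with bounded ramification.

## 1. Introduction

Let $X$ be a connected normal proper variety over a perfect field $k$ of characteristic $p$. Let $D$ be an effective Cartier divisor and put $U=X\setminus|D|$. Consider all morphisms $i:T\to X$ whose image meets $U$, where $T$ is a smooth projective curve over a finite extension of $k$. The group $\pi_1(X,D)$ is the quotient of $\pi_1(U)$ by the closed normal subgroup generated by the images of the upper ramification groups
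$$G_t^u,\qquad t\in|i^*D|,\quad u>\operatorname{ord}_t(i^*D)-1 .$$
If $X$ is a curve, it suffices to take $T=X$. Omitting the shift by $1$, as some authors do, does not affect the question of finite generation. We write $d(G)$ for the least number of topological generators of $G$.

### Previous results

Shafarevich asked whether the Galois group of the maximal extension of a number field unramified outside a finite set is finitely generated (see [SZ]). Harbater [Ha] conjectured, for tame Galois extensions of $\mathbb Q$, a bound on the number of generators that is logarithmic in the product of the ramified primes. Over function fields the wild ramification must be bounded, because of Artin–Schreier covers. The corresponding question is whether $\pi_1(X,D)$ is finitely generated when $k$ is finite.

Without wild ramification much is known. Grothendieck proved finite generation for proper varieties and for tame fundamental groups of curves. Shusterman [Sh] proved finite presentation for projective curves, and this was extended in [ESS, LSS, AHLS]. In these cases the geometric fundamental group is already finitely generated. That fails for $(\mathbb P^1,2\infty)$, as the covers $y^p-y=ax$ with $a\in\bar k$ show.

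For general $D$, the best result I know is Hiranouchi's theorem [Hi] that $\pi_1(X,D)$ is *small*: it has finitely many open subgroups of each index. Small groups need not be finitely generated. An example is $\prod_\ell(\mathbb Z/\ell)^\ell$.

### New results

**Theorem A.** *If $k$ is finite, then $\pi_1(X,D)$ is topologically finitely generated. If $X$ is a geometrically connected curve of genus $g$, then*
$$d(\pi_1(X,D))\le C\,p\,[k:\mathbb F_p]\,(g+1+\deg D),$$
*where $C$ is an absolute constant.*

Linear growth in $\deg D$ is optimal. By Artin–Schreier theory, $\pi_1(\mathbb P^1,m\infty)$ has an elementary abelian quotient of rank at least $[k:\mathbb F_p](m-1)/2$.

The proof uses two further new theorems.

**Theorem B (de Jong's conjecture).** *Let $V$ be a normal variety over a finite field $k$ of characteristic $p$, and let $F$ be a finite field of any characteristic $\ell\ne p$. Every continuous representation $\pi_1(V)\to GL_n(F((t)))$ has finite image on the geometric fundamental group.*

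De Jong [dJ2] formulated this conjecture and proved it for $n\le2$. Gaitsgory [Ga2] treated $\ell\neq2$ by carrying out geometric Langlands with $F((t))$-coefficients. The case $\ell=2$ is new, and Theorem A needs it. Our proof is uniform in $\ell$ and does not use [Ga2]. It deduces the conjecture from geometric Langlands with $\overline{\mathbb Q}_\ell$-coefficients.

**Theorem C.** *Let $k$ be algebraically closed, and let $X$ be smooth and projective of dimension at least $2$. Let $H$ be a very ample divisor with $H-4D$ ample. For every smooth $Z\in|H|$ not contained in $|D|$, the map $\pi_1(Z,D|_Z)\to\pi_1(X,D)$ is surjective.*

Wild Lefschetz theorems were known for the abelianization [KS] and for local systems of bounded rank [HT]. Iterating Theorem C gives one curve that preserves the monodromy of all local systems bounded by $D$, of all ranks. For such $(X,D)$ this answers the question of Deligne recorded in [ES].

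### Method

In [Sh], a finiteness property of a profinite group is reduced to bounds on cohomology that are linear in the dimension of each simple module. These bounds come from the Hochschild–Serre sequence, where the kernel and cokernel of $\mathrm{Frob}-1$ cancel.

We apply this strategy to generators instead of relations. This forces us to allow nonabelian coefficients $S^N$, with $S$ a finite simple group. The cancellation from [Sh] gives a presentation of a deformation ring in Corollary 3.3. A similar cancellation, for multiplication by $\ell$, drives the proof of Theorem B.

The deep inputs are the classification of finite simple groups, Lafforgue's purity theorem [La], and the geometric Langlands theorem for $GL_n$ [FGV, Ga1]. All homomorphisms and cocycles are continuous. Constants in $O(\cdot)$ are absolute.

## 2. Preliminaries on curves

In §§2–5, $X$ is a smooth projective geometrically connected curve of genus $g$ over $k=\mathbb F_q$. If $D=0$, then $d(\pi_1(X,D))\le 2g+1$ by Grothendieck. So we assume $D=\sum m_x x\neq0$, and $U$ is affine. Put
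$$\Pi=\pi_1(X,D),\qquad \bar\pi=\pi_1(U_{\bar k}),\qquad h=h(X,D)=[k:\mathbb F_p](g+1+\deg D).$$
Let $\sigma\in\pi_1(U)$ lift Frobenius.

**(2.1)** A cover of $X$ corresponding to a finite $\Pi$-set has different at most the pullback of $D$. Indeed, for a local Galois extension with group $G$, the valuation of the different, normalized on the base, is $\int_{-1}^\infty(1-|G^u|^{-1})\,du$.

**(2.2)** Let $\Pi'\subset\Pi$ be open of index $N$. Let $X'$ be the corresponding cover, viewed over its constant field $k'$, and let $D'$ be the pullback of $D$. Then $\Pi'$ is a quotient of $\pi_1(X',D')$, and
$$h(X',D')\le 2Nh.$$
The first assertion holds because $G_{x'}^v\subset G_x^{v/e}$ for $v\geq0$, where $e$ is the ramification index. The second follows from $[k':k]\le N$ and the Hurwitz inequality $[k':k](2g'-2)\le N(2g-2+\deg D)$.

**(2.3)** For an $\ell$-adic or mod $\ell$ representation $E$ of $\Pi$, with $\ell\neq p$, the Grothendieck–Ogg–Shafarevich formula gives
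$$-\chi(U_{\bar k},E)\le(2g-2+\deg D)\dim E.$$
Hence $|H^1(\bar\pi,M)|\le|M|^{2g+\deg D}$ for every finite $\Pi$-module $M$ of order prime to $p$.

**(2.4)** Both $\bar\pi$ and $\widehat{\mathbb Z}$ have cohomological dimension at most $1$. For such $M$, the Hochschild–Serre sequence therefore gives
$$0\to(M^{\bar\pi})_\sigma\to H^1(\pi_1(U),M)\to H^1(\bar\pi,M)^\sigma\to0,\qquad H^2(\pi_1(U),M)=H^1(\bar\pi,M)_\sigma .$$

## 3. De Jong's conjecture

### 3.1. A cancellation lemma

Let $\mathcal O$ be a regular local ring with maximal ideal $\mathfrak n$ and residue field $\kappa$, such that $\ell\in\mathfrak n\setminus\mathfrak n^2$. Let $\Phi$ be an automorphism of $\mathcal O$ that acts trivially on $\kappa$. For a finitely generated $\mathcal O$-module $M$ with a $\Phi$-semilinear endomorphism, also written $\Phi$, put
$$\tau(M)=\sum_i(-1)^i\operatorname{Tr}\big(\Phi\mid \operatorname{Tor}_i^{\mathcal O}(M,\kappa)\big)\in\kappa .$$
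This is additive in exact sequences. For a perfect complex $K$ with a semilinear endomorphism, the hyper-Tor spectral sequence gives
$$\sum_i(-1)^i\tau(H^iK)=\operatorname{Tr}(\Phi\mid K\otimes^L\kappa).\tag{3.1}$$

**Lemma 3.1.** *If an equivariant map $M\to M'$ becomes an isomorphism after inverting $\ell$, then $\tau(M)=\tau(M')$.*

This is an equivariant form of the usual construction of specialization maps on Grothendieck groups.

*Proof.* By additivity it suffices to show that $\tau(M)=0$ when $\ell M=0$. There is an equivariant spectral sequence
$$\operatorname{Tor}_i^{\mathcal O/\ell}\big(M,\operatorname{Tor}_j^{\mathcal O}(\mathcal O/\ell,\kappa)\big)\Rightarrow\operatorname{Tor}_{i+j}^{\mathcal O}(M,\kappa).$$
It has finitely many nonzero terms, because $\mathcal O/\ell$ is regular. Only the rows $j=0,1$ occur. They are equivariantly isomorphic, because $\Phi(\ell)=\ell$. Their traces cancel. ∎

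### 3.2. Reductions

By [dJ2, §2], it suffices to prove Theorem B for a smooth projective curve $X$. We later use only the case of affine curves, where this reduction is immediate. There inertia acts quasi-unipotently, hence through a finite group in characteristic $\ell$. So the representation becomes unramified on the cover defined by a deep congruence subgroup.

Put $\Lambda=F[[t]]$, $\kappa=F((t))$ and $\Gamma=\pi_1(X_{\bar k})$. After passing to a finite cover, we may assume that $g\ge2$ and that the image is pro-$\ell$. After finite extensions of $\kappa$ and $k$, we may assume that $\mu_p\subset F$, and that the composition factors under $\Gamma$ are absolutely irreducible and invariant under a Frobenius lift $\sigma$.

It suffices to show that each composition factor has finite image. Indeed, $\Gamma$ is finitely generated, and a topologically finitely generated unipotent group in characteristic $\ell$ is finite.

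Let $\rho$ be such a factor, of dimension $n$. Choose $J$ with $\rho(\sigma\gamma\sigma^{-1})=J\rho(\gamma)J^{-1}$. After enlarging $\kappa$, we may assume $\det J=1$. Conjugation by $J$ preserves the $\Lambda$-lattice spanned by $\rho(\Gamma)$ in $M_n(\kappa)$. So $J$ and $\rho(\Gamma)$ generate a bounded group. In a suitable basis, $\rho$ thus extends to
$$\rho:\pi_1(X)\to GL_n(\Lambda),\qquad\rho(\sigma)=J .$$
By class field theory, $\det\rho$ has finite order. This settles $n=1$, so let $n\ge2$.

### 3.3. A family through $\rho$

Let $W=W(F)$. Let $R$ be the universal framed deformation ring, over $W[[t]]$, of $\rho|_\Gamma$ modulo $t$. Let $\rho_R$ be the universal representation. The representation $\rho|_\Gamma$ defines a surjection $R\to\Lambda$, with kernel $\mathfrak p$.

*The ring $R_{\mathfrak p}$ is regular, and $\ell$ is part of a regular system of parameters.*

To see this, note that every deformation factors through the maximal pro-$\ell$ quotient of $\Gamma$, which is a pro-$\ell$ surface group. So $R$ is the quotient of a power series ring $P$ over $W[[t]]$, in $2gn^2$ variables, by the matrix relation $\prod[a_i,b_i]=1$. Since the product has determinant $1$, this amounts to $n^2-1$ equations.

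At $\rho$, the differential of the product of commutators has cokernel in $M_n(\kappa)$ equal to $H^2$ of the discrete surface group with coefficients in $\operatorname{ad}\rho$. By Poincaré duality and Schur's lemma, this has dimension $1$. So the Jacobian of the $n^2-1$ equations has full rank over $\kappa$. Together with $\ell$, they form part of a regular system of parameters of the corresponding localization of $P$. This proves the claim.

Lift $J$ to $\tilde J\in GL_n(W[[t]])$. Define a $W[[t]]$-automorphism $\Phi$ of $R$ by
$$\Phi(\rho_R(\gamma))=\tilde J^{-1}\rho_R(\sigma\gamma\sigma^{-1})\tilde J .$$
The map $R\to\Lambda$ is $\Phi$-invariant. So §3.1 applies to $\mathcal O=R_{\mathfrak p}$, and we define $\tau$ on $R$-modules by localizing.

The operator $v\mapsto\tilde J\Phi(v)$ gives the local system $E_R$ on $X_{\bar k}$ attached to $\rho_R$ a $\Phi$-semilinear Frobenius structure. Over $\Lambda$ it specializes to the Frobenius structure of $\rho$.

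Finally, replace $R$ by its quotient by the $\ell$-power torsion. This does not change $R_{\mathfrak p}$, and it makes $R$ flat over $\mathbb Z_\ell$.

### 3.4. The candidate automorphic function

We recall the construction of Piatetski-Shapiro and Shalika, in the language of [FGKV]. Consider pairs $(M,s)$, where $M$ is a rank $n$ bundle on $X$ and $s$ is a nonzero rational map $\Omega^{n-1}\to M$. The line subbundle generated by $s$ is $\Omega^{n-1}(\operatorname{div}s)$. Put
$$\delta(M)=\deg M-n(n-1)(g-1).$$

The Hecke operator $T_{x,i}$ sums a function over the pairs $(M',s)$ with $M'\subset M$ and $M/M'\cong k(x)^i$. Identify the Hecke algebra at $x$ with symmetric Laurent polynomials in $y_x=(y_{x,1},\dots,y_{x,n})$ by
$$e_i(y_x)=q_x^{i(i-1)/2}T_{x,i}.$$
The complete symmetric polynomial $h_j(y_x)$ then sums over all $M'$ of colength $j$ at $x$ [Ma, Ch. V].

For regular $s$, let $Z(M,s)$ be the scheme of chains of subsheaves $0=M_0\subset\dots\subset M_n\subset M$ with isomorphisms $\Omega^{n-i}\cong M_i/M_{i-1}$, the first of which is $s$. The quotient $M/M_n$ is torsion of degree $\delta(M)$. Let $\mathrm{ev}:Z(M,s)\to\mathbb A^1$ be the sum of the $n-1$ successive extension classes in $H^1(X,\Omega)$.

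Fix a nontrivial character $\psi:k\to\mu_p$. Put
$$\varphi_0(M,s)=\sum_{z\in Z(M,s)(k)}\psi(\mathrm{ev}\,z)$$
if $s$ is regular and $\delta(M)=0$. Put $\varphi_0(M,s)=0$ otherwise. This is the Fourier series of the Whittaker function supported on the identity double coset.

Let $\lambda=(\lambda_x)$ be a finitely supported family of dominant weights $\lambda_{x,1}\ge\dots\ge\lambda_{x,n}$. Write $s_\lambda(y)=\prod_xs_{\lambda_x}(y_x)$ for the product of Schur functions. The Shintani–Casselman–Shalika formula [FGKV, Theorem 2.1 and §5] says that $s_\lambda(y)$ carries that Whittaker function to one supported on flagged bundles with $i$-th graded piece $\Omega^{n-i}(\sum_x\lambda_{x,n+1-i}\,x)$. Consequently $s_\lambda(y)\varphi_0$ vanishes at $(M,s)$ unless
$$\operatorname{div}s=\sum_x\lambda_{x,n}\,x\quad\text{and}\quad\delta(M)=\sum_x|\lambda_x|\deg x.\tag{3.2}$$
This is a statement over $\mathbb Z[1/p,\mu_p]$, so it holds over $\kappa$.

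Let $\alpha_x$ be the tuple of eigenvalues of $\rho(\mathrm{Frob}_x)$. Define the $\kappa$-valued function
$$\varphi=\sum_\lambda s_\lambda(\alpha)\,s_\lambda(y)\varphi_0 .$$
By (3.2), the sum is finite at each pair. It has the following properties.

**(a)** $\varphi(M,s)=0$ unless $n\deg\operatorname{div}s\le\delta(M)$. This follows from (3.2).

**(b)** $e(y_x)\varphi=e(\alpha_x^{-1})\varphi$ for every symmetric Laurent polynomial $e$. Indeed, the coefficient of $s_\mu$ in $e(y)s_\lambda(y)$ equals that of $s_\lambda$ in $e(y^{-1})s_\mu(y)$.

**(c)** If $s$ is regular, only weights $\lambda\ge0$ contribute. Cauchy's identity $\sum_{\lambda\ge0}s_\lambda(\alpha)s_\lambda(y)=\prod_i\sum_j\alpha_i^jh_j(y)$, applied at each $x$, gives
$$\varphi(M,s)=\sum_{z\in Z(M,s)(k)}\psi(\mathrm{ev}\,z)\,L(M/M_n),\tag{3.3}$$
where, for a torsion sheaf $T$,
$$L(T)=\prod_x\ \sum_{0=T_0\subset\dots\subset T_n=T_x}\ \prod_i\alpha_{x,i}^{\operatorname{length}(T_i/T_{i-1})}.$$

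**(d)** $\varphi\ne0$. Take $M=M_n$ with all $n-1$ extension classes nonzero. Since $g\ge2$, the chain is the Harder–Narasimhan filtration, so it is unique. Summing over the isomorphisms gives $\varphi(M,s)=(-1)^{n-1}$.

### 3.5. Automorphy

**Proposition 3.2.** *The value $\varphi(M,s)$ is independent of $s$.*

*Proof.* Let $s_0,s_1$ be given. By (b) with $e=e_n$, replacing $M$ by $M(x)$ multiplies $\varphi$ by a nonzero constant. So we may twist $M$ by a large effective divisor and assume that $s_0$ and $s_1$ are regular. By comparing with a third section if necessary, we may assume that they are linearly independent over $k$.

Put $s_u=(1-u)s_0+us_1$ and $d=\delta(M)$. Let $\nu:Z\to\mathbb A^1$ be the family with fibres $Z_u=Z(M,s_u)$.

Let $Q$ be the Quot scheme of length $d$ torsion quotients of $M$. It receives the map $Z\to Q$ given by $M/M_n$. Let $r:\tilde Q\to Q$ be the scheme of complete flags in the quotient. The scheme $\tilde Q$ is smooth and maps to $X^d$, and $r$ is small. For a local system $E$ on $X_{\bar k}$, put
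$$\mathrm{Spr}_E=Rr_*(E^{\boxtimes d}),\qquad\mathcal K_E=R\nu_!\big(\mathrm{Spr}_E|_Z\otimes\mathrm{ev}^*\mathcal L_\psi\big).$$
By smallness, $\mathrm{Spr}_E$ is a shifted intermediate extension from the locus where $r$ is an $\mathfrak S_d$-torsor, for any coefficient ring. Hence $\mathfrak S_d$ acts on both complexes, compatibly with Frobenius and with change of coefficients.

For $\overline{\mathbb Q}_\ell$-coefficients, $\mathrm{Spr}_E^{\mathfrak S_d}$ is Laumon's sheaf [Ga1, §1]. So $\mathcal K_E^{\mathfrak S_d}$ is, up to shift and twist, the restriction to our line of Laumon's complex $\mathcal S'_E$ on the stack of pairs $(M,s)$ [FGV, §3.1]. We use the following theorem.

> **Theorem** ([FGV, §§3–6] together with [Ga1]). There is an open substack $\mathcal C\subset\mathrm{Bun}_n$, containing every sufficiently positive twist of any given bundle, with the following property. For every irreducible rank $n$ $\overline{\mathbb Q}_\ell$-local system $E$ on $X_{\bar k}$, the restriction of $\mathcal S'_E$ to the pairs with $M\in\mathcal C$ is pulled back from $\mathcal C$.

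We may assume $M\in\mathcal C$. Then $\mathcal K_E^{\mathfrak S_d}$ is a constant complex for every such $E$.

Now take $E=E_R$ and write $\mathcal K=\mathcal K_{E_R}$. Sheaves over $R$ mean compatible systems over the finite rings $R/\mathfrak m^i$. Our complexes are constructible of finite Tor-dimension. So their geometric cohomology complexes are perfect over $R$ and commute with derived change of coefficients. They carry $\Phi$-semilinear Frobenius operators. For $u=0,1$, put
$$\tau_u=\sum_i(-1)^i\,\tau\big(H^i(\mathcal K_u)^{\mathfrak S_d}\big).$$

*Step 1: $\tau_0=\tau_1$.* Choose $n^2$ elements of $\Gamma$ whose images under $\rho$ form a basis of $M_n(\kappa)$. The determinant of their images under $\rho_R$ is an element $\eta\in R\setminus\mathfrak p$.

The ring $R[1/\ell]$ is Jacobson, with residue fields at closed points finite over $\mathbb Q_\ell$. So each closed point of $\operatorname{Spec}R[1/\ell\eta]$ defines an irreducible $\overline{\mathbb Q}_\ell$-local system. By the theorem, the map of perfect complexes
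$$R\Gamma(\mathbb A^1_{\bar k},\mathcal K)[1/\ell]^{\mathfrak S_d}\longrightarrow\mathcal K_u[1/\ell]^{\mathfrak S_d}$$
is an isomorphism at each of these points. It is therefore an isomorphism over $R[1/\ell\eta]$, and so over $R_{\mathfrak p}[1/\ell]$. By Lemma 3.1, both $\tau_0$ and $\tau_1$ equal $\sum_i(-1)^i\tau\big(H^i(\mathbb A^1_{\bar k},\mathcal K)^{\mathfrak S_d}\big)$.

*Step 2: $\tau_u=\varphi(M,s_u)$.* Let $\mathcal H^j$ be the cohomology sheaves of $\mathrm{Spr}_{E_R}$. Consider a geometric point of $Q$ with quotient $T=\bigoplus T_x$, where $T_x$ has length $d_x$. The stalk of $\mathcal H^*$ there is
$$\operatorname{Ind}_{\prod\mathfrak S_{d_x}}^{\mathfrak S_d}\ \bigotimes_x\Big(H^*(\mathrm{Fl}(T_x),\mathbb Z_\ell)\otimes E_{R,x}^{\otimes d_x}\Big).$$
Here $\mathrm{Fl}(T_x)$ is the variety of complete flags of submodules. It is a Springer fibre of type A, so its cohomology is free and lies in even degrees.

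After choosing bases of the $E_{R,x}$, the stalk has the form $B\otimes_{\mathbb Z_\ell}R$ for a $\mathbb Z_\ell[\mathfrak S_d]$-lattice $B$. Since $R$ is flat over $\mathbb Z_\ell$, its invariants are the free direct summand $B^{\mathfrak S_d}\otimes R$. So $\mathcal G^j=(\mathcal H^j)^{\mathfrak S_d}$ is a constructible $R$-sheaf with free stalks. Modulo $\mathfrak m^i$, it is the stable image of the invariants modulo higher powers of $\mathfrak m$.

Taking invariants is exact after inverting $\ell$. So the hypercohomology spectral sequence, Lemma 3.1 and (3.1) give
$$\tau_u=\sum_j(-1)^j\operatorname{Tr}\Big(\mathrm{Frob}\ \Big|\ R\Gamma_c\big(Z_{u,\bar k},(\mathcal G^j\otimes_R\Lambda)\otimes\mathrm{ev}^*\mathcal L_\psi\big)\Big).$$
Over $\Lambda$, Frobenius is linear. Apply the Grothendieck trace formula over each finite ring $\Lambda/t^i$. It expresses $\tau_u$ as a sum over $z\in Z_u(k)$. The term at $z$ is $\psi(\mathrm{ev}\,z)$ times a product over the closed points $x$ in the support of $T=M/M_n$. The factor at $x$ is the trace of $\mathrm{Frob}_x\otimes\rho(\mathrm{Frob}_x)$ on
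$$\big(H^*(\mathrm{Fl}(T_{\bar x}),\mathbb Z_\ell)\otimes(\mathbb Z_\ell^n)^{\otimes d_x}\big)^{\mathfrak S_{d_x}}\otimes_{\mathbb Z_\ell}\Lambda .$$

The invariant lattice is an algebraic representation of $GL_n$ over $\mathbb Z_\ell$, with a commuting Frobenius action. So this trace can be computed from its weight spaces over $\mathbb Q_\ell$. The weight $(j_1,\dots,j_n)$ space is
$$H^*(\mathrm{Fl}(T_{\bar x}),\mathbb Q_\ell)^{\mathfrak S_{j_1}\times\dots\times\mathfrak S_{j_n}}.$$
By [BM], this is the cohomology of the variety of partial flags of submodules with successive lengths $j_1,\dots,j_n$. The trace of Frobenius on it counts the rational flags. The product of the local factors is therefore $L(T)$, and (3.3) gives $\tau_u=\varphi(M,s_u)$. ∎

### 3.6. Proof of Theorem B

We conclude as in [dJ2, §4]. We may now regard $\varphi$ as a nonzero function of $M$ alone.

If $\varphi(M)\ne0$, then (a), applied to every $s$, bounds the degrees of all line subbundles of $M$ in terms of $\deg M$. Such bundles form a bounded family. So $\varphi$ has finite support in each degree.

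Fix a closed point $x_0$. Since $\det\rho$ has finite order, (b) shows that $\varphi$ is invariant under twisting by $\mathcal O_X(mx_0)$ for some $m>0$. Modulo this twist, $\varphi$ is a nonzero finitely supported eigenvector of the operators $T_{x,i}$, which have integer matrices. Its eigenvalues are therefore algebraic over $\mathbb F_\ell$, so they lie in $F$.

By (b) and Chebotarev's theorem, $\operatorname{tr}\rho$ takes values in $F$. Choose $\gamma_1,\dots,\gamma_{n^2}$ whose images span $M_n(\kappa)$. Then $\rho(\gamma)$ is determined by the elements $\operatorname{tr}\rho(\gamma\gamma_i)\in F$. So $\rho$ has finite image. ∎

The next deduction follows de Jong [dJ2, Theorem 3.5]. We do not fix the determinant, so that $\ell$ may divide $n$.

**Corollary 3.3.** *Let $\ell\ne p$. Every geometrically irreducible representation $\bar\rho:\pi_1(U)\to GL_n(\overline{\mathbb F}_\ell)$ lifts to the ring of integers of a finite extension of $\mathbb Q_\ell$.*

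*Proof.* Realize $\bar\rho$ over a finite field $F$, and let $R'$ be its universal deformation ring. On the finite-dimensional space $H^1(\bar\pi,\operatorname{ad}\bar\rho)$, the kernel and cokernel of $\sigma-1$ have equal dimension. So (2.4) gives $h^1-h^2=1$, where $h^i=\dim H^i(\pi_1(U),\operatorname{ad}\bar\rho)$. The ring $R'$ has a presentation over $W(F)$ with $h^1$ variables and at most $h^2$ relations. Hence $\dim R'\ge2$.

It suffices to show $R'[1/\ell]\ne0$. Otherwise $\dim R'/\ell\ge2$. Impose on $R'/\ell$ the single equation $\det\rho(\sigma)=\det\bar\rho(\sigma)$, and normalize a one-dimensional quotient domain. This gives a map $R'\to F'[[t]]$ with infinite image, where $F'$ is finite.

By Theorem B, the resulting representation $\rho$ has finite geometric image. Some power of $\rho(\sigma)$ centralizes that image, so it is scalar. Its determinant has finite order. Hence $\rho$ has finite image, and its traces lie in $F'$. But $R'$ is topologically generated over $W(F)$ by traces, a contradiction. ∎

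## 4. Three counting results

### 4.1. Coefficients of characteristic $\ell\neq p$

The use of $L$-functions in the next lemma is inspired by Deligne's finiteness theorem [EK].

**Lemma 4.1.** *Let $E_1,\dots,E_r$ be rank $n$ $\overline{\mathbb Q}_\ell$-local systems on $U$ that are irreducible and pairwise nonisomorphic on $U_{\bar k}$. If every $E_i\otimes E_j^\vee$ factors through $\Pi$, then $r\le p^{O(n^2h)}$.*

*Proof.* Put $b=n^2(2g+\deg D)$. Let $c_{ij}$ be the coefficient of $T^b$ in $L(U,E_i\otimes E_j^\vee,T)$.

For $i\ne j$, this $L$-function is a polynomial of degree less than $b$, by (2.3). So $c_{ij}=0$.

For $i=j$, it equals $P(T)/(1-qT)$ with $\deg P\le b$. By [La], $E_i\otimes E_i^\vee$ is pure of weight $0$. By [De1], its $H^1_c$ has weights at most $1$. So $c_{ii}=q^bP(1/q)\ne0$. Thus the matrix $(c_{ij})$ has rank $r$.

Cauchy's identity, applied to the Euler product, gives
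$$c_{ij}=\sum_\lambda s_\lambda(E_i)\,s_\lambda(E_j^\vee).$$
Here $\lambda=(\lambda_x)_{x\in U}$ runs over families of partitions with $\sum|\lambda_x|\deg x=b$, and the Schur functions are evaluated at Frobenius eigenvalues. So $r$ is at most the number of such families.

That number is the coefficient of $T^b$ in $\prod_{i\ge1}Z(U,T^i)$, where $Z$ denotes the zeta function. By the Weil bounds, it is at most
$$q^{2b}\prod_{i\ge1}Z(X,q^{-2i})\le q^{2b}e^{O(g+1)}.\qquad∎$$

**Proposition 4.2.** *Let $\theta_1,\dots,\theta_r:\Pi\to PGL_n(\overline{\mathbb F}_\ell)$ be irreducible and pairwise nonconjugate on $\bar\pi$. Suppose that for each $x\in|D|$ their restrictions to the decomposition group $G_x$ are conjugate. Then $r\le p^{O(n^2h)}$.*

*Proof.* We have $H^2(\pi_1(U),\mathbb Q_v/\mathbb Z_v)=0$ for every prime $v$. For $v=p$, this follows from Artin–Schreier theory, since $U$ is affine. For $v\ne p$, it follows from (2.4), since $1$ is not an eigenvalue of Frobenius on $H^1(U_{\bar k},\mathbb Q_v)$. So each $\theta_i$ lifts to a representation $\rho_i:\pi_1(U)\to GL_n(\overline{\mathbb F}_\ell)$.

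On each $G_x$ with $x\in|D|$, the representation $\rho_i$ is a twist of $\rho_1$ by a character. By class field theory, the product of the principal unit groups at these points embeds in $\pi_1(U)^{\rm ab}$. So the wild parts of these local characters extend to a global character of $p$-power order. After twisting, all the $\rho_i$ are isomorphic on each wild inertia group.

For $u>m_x-1$, the group $G_x^u$ now acts on every $\rho_i$ by the same scalar character. Lift $\rho_i$ to $E_i$ by Corollary 3.3. The pro-$p$ group $G_x^u$ acts trivially on the reduction of $E_i\otimes E_j^\vee$, hence on $E_i\otimes E_j^\vee$ itself. Now apply Lemma 4.1. ∎

### 4.2. Coefficients of characteristic $p$

**Proposition 4.3.** *Let $\mathcal A$ be a finite associative $\mathbb F_p$-algebra with an action of $\Pi$. Then $|H^1(\Pi,\mathcal A^\times)|\le|\mathcal A|^{O(ph)}$.*

*Proof.* We use the Lang–Katz description of mod $p$ representations by Frobenius modules. Let $V$ be a finite $\mathbb F_p[\Pi]$-module. Choose a finite quotient $G$ of $\Pi$ through which the action factors, with corresponding cover $\pi:Y\to X$. Put
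$$\mathcal D(V)=(V\otimes_{\mathbb F_p}\pi_*\mathcal O_Y)^G.$$
This is a vector bundle of rank $\dim V$. It has a $p$-linear operator $\mathrm{Fr}$, induced by the $p$-th power map on $\mathcal O_Y$. The module $V$ is recovered as the $\mathrm{Fr}$-invariants of $\mathcal D(V)\otimes k(X)^{\rm sep}$.

We claim that
$$V\otimes\mathcal O_Y(-\pi^*D)\subset\pi^*\mathcal D(V)\subset V\otimes\mathcal O_Y.\tag{4.1}$$
Only the first inclusion needs proof. Take a local basis $(y_i)$ of $\pi_*\mathcal O_Y$. Its trace-dual basis $(y_i^*)$ lies in the inverse different, and
$$v\otimes1=\sum_iy_i^*\sum_{\gamma\in G}\gamma v\otimes\gamma y_i.$$
The inner sums are invariant, so the claim follows from (2.1). By (4.1), line subbundles of $\mathcal D(V)$ have degree at most $0$, and line bundle quotients have degree at least $-\deg D$.

By the Weil bounds, there is a closed point $x_0\in U$ of degree $O(g+1+\deg D)$. Choose a multiple $B$ of $x_0$ with
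$$2g+\deg D+\deg x_0\le\deg B=O(g+1+\deg D).$$
Serre duality gives $H^1(\mathcal D(V)(B-x_0))=0$ for every $V$. So the global sections of $\mathcal D(V)(B)$ surject onto its fibre at $x_0$.

The set $H^1(\Pi,\mathcal A^\times)$ classifies free right $\mathcal A$-modules $V$ of rank one with a compatible $\Pi$-action. For such $V$, the fibre of $\mathcal D(V)$ at $x_0$ becomes free of rank one over the fibre of $\mathcal D(\mathcal A)$ after a field extension. By the Noether–Deuring theorem, it is already free.

Lift a generator to $v\in H^0(\mathcal D(V)(B))$. By Nakayama's lemma, $v$ is a basis of $\mathcal D(V)$ over $\mathcal D(\mathcal A)$ at the generic point. In the same way, choose a generic basis $w\in H^0(\mathcal D(V^\vee)(B))$, where $V^\vee=\operatorname{Hom}_{\mathcal A}(V,\mathcal A)$. Then
$$a=w(v),\qquad a'=w(\mathrm{Fr}\,v)$$
are sections of $\mathcal D(\mathcal A)((p+1)B)$. The section $a$ is generically invertible, and $\mathrm{Fr}\,v=v\,a^{-1}a'$. So the pair $(a,a')$ determines $V$.

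Since $\mathcal D(\mathcal A)(-x_0)$ has no sections,
$$\dim_kH^0\big(\mathcal D(\mathcal A)((p+1)B)\big)\le\big((p+1)\deg B+\deg x_0\big)\dim_{\mathbb F_p}\mathcal A .$$
So there are at most $|\mathcal A|^{O(ph)}$ pairs. ∎

**Corollary 4.4.**

1. *Every finite simple $\Pi$-module $M$ satisfies $|Z^1(\Pi,M)|\le|M|^{O(ph)}$.*
2. *Let $F$ be a finite field of characteristic $p$. At most $|F|^{O(pn^2h)}$ actions of $\Pi$ on the ring $M_n(F)$ induce a given action on its centre $F$.*

*Proof.* (1) If $p\nmid|M|$, use (2.3) and (2.4). Otherwise apply Proposition 4.3 to the square-zero algebra $\mathbb F_p\oplus M$, whose unit group is $\mathbb F_p^\times\times M$.

(2) Fix one such action on $\mathcal A=M_n(F)$. The others correspond to cocycles with values in $\mathcal A^\times/F^\times$. Each cohomology class contains at most $|\mathcal A|$ cocycles. Each nonempty fibre of the boundary map
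$$H^1(\Pi,\mathcal A^\times/F^\times)\to H^2(\Pi,F^\times)$$
is a quotient of $H^1(\Pi,\mathcal A'^\times)$ for a twist $\mathcal A'$ of $\mathcal A$ [Se, I.5.7]. Proposition 4.3 bounds these fibres.

The kernel of $\pi_1(U)\to\Pi$ is generated by pro-$p$ groups, so it has no nontrivial homomorphism to $F^\times$. Therefore $H^2(\Pi,F^\times)$ injects into $H^2(\pi_1(U),F^\times)$. By (2.3) and (2.4), the latter has order at most $|F|^{2g+\deg D}$. ∎

### 4.3. Permutation representations

**Proposition 4.5.** *Consider homomorphisms $\Pi\to\mathfrak S_m$ whose restrictions to the groups $G_x$, for $x\in|D|$, are prescribed up to conjugacy. Their restrictions to $\bar\pi$ fall into at most $(m!)^{2g}m^{2m\deg D}$ conjugacy classes.*

*Proof.* We lift the corresponding degree $m$ covers of $X_{\bar k}$ to characteristic zero, all with the same branch divisor, by formal patching.

Put $W=W(\bar k)$, and lift $X_{\bar k}$ to a smooth projective curve $\mathcal X$ over $W$. At a geometric point $x$ of $D$, the prescribed cover of $\bar k[[t]]$ is a product of rings $\bar k[[z]]$. In each factor, $t$ is a power series in $z$. Lift these power series to $zW[[z]]$.

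By Weierstrass preparation, this gives a free $W[[t]]$-algebra $\mathcal B_x$ of rank $m$. By (2.1), its discriminant has Weierstrass degree at most $m\,m_x$. These discriminants define a relative effective divisor $\Delta\subset\mathcal X$ of degree at most $m\deg D$. Fix these choices.

Given one of our covers, its restriction to $U_{\bar k}$ lifts uniquely to an étale cover modulo each $p^i$. Glue this lift to the algebras $\mathcal B_x/p^i$ by the Beauville–Laszlo theorem. The gluing isomorphisms are the unique lifts of isomorphisms chosen modulo $p$. Grothendieck's existence theorem then gives a finite flat cover of $\mathcal X$ with discriminant divisor $\Delta$.

On the geometric generic fibre, the local monodromy at a point of multiplicity $j$ in $\Delta$ is a product of at most $j$ transpositions. There are at most $m^{2j}$ such permutations. By the Riemann existence theorem, there are at most $(m!)^{2g}m^{2\deg\Delta}$ possibilities for the geometric generic cover away from $\Delta$.

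An isomorphism between two of these is defined over a finite extension of $\operatorname{Frac}W$. It extends over the corresponding base change of $\mathcal X\setminus\Delta$, because that scheme is normal and the scheme of isomorphisms is finite étale. So the two original covers of $U_{\bar k}$ are isomorphic. ∎

## 5. Proof of Theorem A for curves

The next criterion plays the role that Lubotzky's formula plays in [Sh].

**Lemma 5.1.** *Let $\Pi$ be a profinite group and $c\geq1$ an integer. Assume:*

1. *$|Z^1(\Pi,M)|\le|M|^c$ for every finite simple $\Pi$-module $M$.*
2. *Whenever a finite group $L$ has a unique minimal normal subgroup $A$, and $A$ is nonabelian, every epimorphism $\Pi\to L/A$ has at most $|A|^c$ surjective lifts to $L$.*

*Then $d(\Pi)\le c+1$.*

*Proof.* Put $d=c+1$. Suppose that $G$ is a finite quotient of least order with $d(G)>d$. By [DL, Theorem 1.4], $G$ is the fibre product $L_j$ of $j$ copies of a group $L$ over $L/A$. Here $A$ is the unique minimal normal subgroup of $L$, and it is complemented if it is abelian. By [LM], $d(L)\le\max(2,d(L/A))\le d$. We use the formulas of [DL, Theorem 2.7].

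Suppose $A$ is abelian. Then $d(L_j)>d$ is equivalent to
$$|\operatorname{End}_L(A)|^j\,|Z^1(L/A,A)|>|A|^d.$$
The left side equals $|Z^1(L_j,A)|$. This contradicts (1).

Suppose $A$ is nonabelian. Let $\Sigma$ be the group of automorphisms of $L$ that are trivial on $L/A$. Then $d(L_j)>d$ is equivalent to $j|\Sigma|>P|A|^d$. Here $P$ is the probability that $d$ elements generate $L$, given that they generate $L/A$. By [DeL, Theorem 1.1], $P\ge53/90$. Composing the $j$ projections $L_j\to L$ with $\Sigma$ gives $j|\Sigma|>|A|^c$ distinct surjective lifts. This contradicts (2). ∎

We also use the following standard consequence of the classification.

**(5.1)** Let $S$ be a nonabelian finite simple group that is not alternating of degree at least $7$. Then there are a finite field $F$, a group $S\subset S_0\subset\operatorname{Aut}S$ of index at most $6$ in $\operatorname{Aut}S$, and an embedding of $S_0$ in the group of ring automorphisms of some $M_n(F)$, such that:

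- $S$ is an absolutely irreducible subgroup of $PGL_n(F)$;
- $|F|^{n^2}\le|S|^{O(1)}$.

For a group of Lie type, take $S_0$ generated by the inner, diagonal and field automorphisms [GLS, §2.5]. Use a nontrivial irreducible module of least dimension for the simply connected algebraic group, over the field where the group splits. Then $n=O(\text{rank})$, while $\text{rank}^2\log|F|=O(\log|S|)$. For the sporadic groups and the Tits group, take $S_0=S$ and any fixed nontrivial absolutely irreducible representation.

We now verify Lemma 5.1 for $\Pi=\pi_1(X,D)$ with $c=O(ph)$. Condition (1) is Corollary 4.4(1). For condition (2), write $A=S^N$ with $S$ simple, and fix an epimorphism $\beta:\Pi\to L/A$.

**Step 1: fixing the local behaviour.** Let $x\in|D|$. By Deligne's theory of close fields [De2], $G_x/G_x^{m_x}$ is a quotient of the absolute Galois group of a $p$-adic field with residue field $k(x)$ and absolute ramification index $m_x$. By [NSW, Theorem 7.4.1], it is generated by $m_x[k(x):\mathbb F_p]+2$ elements. These numbers add up to at most $3h$.

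Choose one decomposition group in $\Pi$ above each $x\in|D|$. A lift of $\beta$ has at most $|A|^{3h}$ possible restrictions to this collection of subgroups. So it suffices to count surjective lifts with prescribed restrictions. On any decomposition group above $|D|$, any two such lifts are conjugate by an element of $A$.

**Step 2: passing to one simple factor.** Through $\beta$, the group $\Pi$ permutes the $N$ factors of $A$ transitively. Let $\Pi'$ be the stabilizer of the first factor. Each surjective lift gives, by conjugation, a homomorphism $\theta:\Pi'\to\operatorname{Aut}S$.

After one lift is fixed, all lifts correspond to cocycles with values in $A$. The $\Pi$-group $A$ is coinduced from the $\Pi'$-group $S$. The nonabelian Shapiro lemma [Se, I.5.8] gives $H^1(\Pi,A)=H^1(\Pi',S)$. So $\theta$ determines the lift up to conjugation by $A$.

All the $\theta$ induce the same map to $\operatorname{Out}S$. By Step 1, they are conjugate under $S$ on each decomposition group of $\Pi'$ above $|D|$.

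Let $\Pi_0$ be the kernel of $\Pi'\to\operatorname{Out}S\times\operatorname{Gal}(\bar k/k)$. Since $S$ is perfect, $\theta(\Pi_0)=S$. Since $\Pi_0$ is normal in $\Pi'$ and $S$ has trivial centralizer in $\operatorname{Aut}S$, the restriction $\theta|_{\Pi_0}$ determines $\theta$. So $\ker(\theta|_{\Pi_0})$ determines $\theta$ up to $|\operatorname{Aut}S|\le|S|^2$ choices.

It remains to bound the number of these kernels by $|S|^{O(pNh)}=|A|^{O(ph)}$.

**Step 3: counting.** In each case we pass to the curve attached to an open subgroup containing $\Pi_0$, and use (2.2).

*Case 1: $S$ is alternating of degree $m\ge7$.* Here $\operatorname{Aut}S=\mathfrak S_m$. Since $m^m\le(m!)^2$, Proposition 4.5 applied to $\Pi'$ gives at most $|S|^{O(Nh)}$ kernels.

In the other cases, choose $F$, $n$ and $S_0$ as in (5.1).

*Case 2: $F$ has characteristic $p$.* The subgroup $\theta^{-1}(S_0)$ has index at most $6N$ in $\Pi$. This subgroup and its action on $F$ depend only on the map to $\operatorname{Out}S$, so they are independent of $\theta$. Corollary 4.4(2) gives at most $|F|^{O(pn^2Nh)}=|S|^{O(pNh)}$ restrictions to it.

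*Case 3: $|F|=\ell^a$ with $\ell\ne p$.* Put $S_1=S_0\cap PGL_n(F)$. The subgroup $\theta^{-1}(S_1)$ is independent of $\theta$ and has index at most $6aN$ in $\Pi$. The restrictions of the $\theta$ to it are geometrically irreducible and locally conjugate. Proposition 4.2 gives at most $p^{O(n^2aNh)}$ kernels. Since $n^2a=O(\log|S|)$, this is $|S|^{O(Nh\log p)}$.

This verifies condition (2). Hence $d(\Pi)=O(ph)$. ∎

We obtain an analogue of Harbater's conjectured bound, with wild ramification allowed.

**Corollary 5.2.** *For every finite Galois extension $L$ of $K=k(X)$,*
$$d(\operatorname{Gal}(L/K))=O\Big(p\,[k:\mathbb F_p]\Big(g+1+\frac{\deg\operatorname{disc}(L/K)}{[L:K]}\Big)\Big).$$

*Proof.* At a ramified point $x$, let $u_x$ be the last upper break and put $m_x=\lceil u_x\rceil+1$. By the formula in (2.1), the normalized valuation of the different is at least $(u_x+1)/2\ge m_x/4$. Apply the theorem with $D=\sum m_xx$. ∎

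## 6. Higher dimension

### Proof of Theorem C

The use of the Hodge index theorem below is in the spirit of Nori's weak Lefschetz theorem [No].

Take a connected Galois cover of $U$ defined by a finite quotient of $\pi_1(X,D)$. We must show that it stays connected over $Z\cap U$.

By Bertini's theorem, the cover stays connected over a general surface cut out by members of $|H|$. Such a surface is smooth, and it meets $Z$ in a smooth connected curve not contained in $|D|$. So we may assume that $X$ is a surface and that $Z$ is a smooth connected curve with
$$Z^2>4\,D\cdot Z .$$
Let $\pi:Y\to X$ be the normalization of $X$ in the cover, of degree $n$. Let $\mathcal R=K_Y-\pi^*K_X$ be its ramification divisor.

*Step 1: $\mathcal R\le2\pi^*D$.* Let $D_0$ be a component of $D$. Take a small affine open set $V\subset X$ meeting $D_0$. On it, choose an equation $\eta$ for $D$ and étale coordinates $x,y$, neither of which is constant on $D_0$. Let $z$ be a regular function on $\pi^{-1}(V)$.

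Consider a general level curve $y=c$. Its normalized cover has different at most the pullback of $D$, by (2.1). So $\eta\,\partial z/\partial x$ is regular on that normalized cover. The coefficients of the characteristic polynomial of $\eta\,\partial z/\partial x$ over $k(X)$ are therefore regular on almost all level curves. Hence they have no pole along $D_0$.

Thus $\eta\,\partial_x$ preserves the local rings of $Y$ at the generic points above $D_0$. The same holds for $\eta\,\partial_y$. The surface $Y$ is smooth at these points, so $\eta^2\,\partial_x\wedge\partial_y$ is a regular section of $K_Y^{-1}$ there. Its divisor is $2\pi^*D-\mathcal R$.

*Step 2: the Hodge index theorem.* Suppose the cover is disconnected over $Z\cap U$. Then $\pi^{-1}(Z)$ has an irreducible component $Z_1$ of degree $n_1\le n/2$ over $Z$.

We use Mumford's intersection pairing on the normal surface $Y$. Let $\mu:\tilde Y\to Y$ be the minimal resolution, and let $\tilde Z_1$ be the strict transform of $Z_1$. Both $\mu^*K_Y-K_{\tilde Y}$ and $\mu^*Z_1-\tilde Z_1$ are effective exceptional $\mathbb Q$-divisors. Adjunction, and the Hurwitz formula for the separable map $Z_1\to Z$, give
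$$(K_Y+Z_1)\cdot Z_1\ \ge\ 2p_a(\tilde Z_1)-2\ \ge\ n_1(K_X+Z)\cdot Z .$$
By Step 1, $K_Y\cdot Z_1\le n_1(K_X+2D)\cdot Z$. Hence
$$Z_1^2\ge n_1(Z^2-2D\cdot Z).$$
On the other hand, the Hodge index theorem gives
$$Z_1^2\le\frac{(Z_1\cdot\pi^*Z)^2}{(\pi^*Z)^2}=\frac{n_1^2}{n}Z^2\le\frac{n_1}2Z^2 .$$
Together these give $Z^2\le4D\cdot Z$, a contradiction. ∎

### End of the proof of Theorem A

By [dJ1], there is an alteration $X'\to X$ with $X'$ smooth and projective. Let $D'$ be the pullback of $D$. Since $X$ is normal, the map $\pi_1(X',D')\to\pi_1(X,D)$ has open image.

Choose a very ample $H$ on $X'$ with $H-4D'$ ample, and apply Theorem C repeatedly over $\bar k$. This gives a smooth curve $T\subset X'_{\bar k}$, defined over a finite extension of $k$. The image of $\pi_1(T,D'|_T)$ in $\pi_1(X',D')$ contains the geometric subgroup, and it maps onto an open subgroup of $\operatorname{Gal}(\bar k/k)$. So this image is open.

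By §5, $\pi_1(T,D'|_T)$ is finitely generated. Thus $\pi_1(X,D)$ has a finitely generated open subgroup, so it is finitely generated. ∎
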